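\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\Hf}{\mathfrak{H}}
\newcommand{\Hor}{\mathsf{H}}
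\newcommand{\Ab}{\bar{A}}
\newcommand{\dt}{\partial_\tau}
\newcommand{\ep}{\epsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{\textit{#1}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Localized Big Bang Stability at Fixed Regularity]{Localized Big Bang Stability at Fixed Regularity in Spacetime Dimensions $n\geq4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the big bang of every sub-critical Kasner solution, with or without a scalar field and in every spacetime dimension $n\geq4$, is stable under perturbations that are small in $H^{s+1}\times H^s$, where $s$ is any integer larger than $\frac{n-1}{2}+1$. The required regularity is therefore independent of the Kasner exponents. The data are needed only on an arbitrary neighborhood of a particle horizon. We also show that smooth solutions induce smooth initial data on the singularity, even where Kasner exponents coincide. As a consequence, we obtain a localized big bang formation theorem in all dimensions that assumes neither a background solution nor distinct eigenvalues.
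\end{abstract}

\maketitle

\section{Introduction}
Hawking's singularity theorem shows that many cosmological spacetimes are past incomplete, but it does not describe the geometry near the ends of the incomplete geodesics. The heuristics in \cite{BKL,DHS} single out a \textit{sub-critical} regime in which a solution should settle down, at each point of space, to a Kasner solution. This regime is non-empty for $n\geq4$ in the presence of a scalar field, and for $n\geq11$ in vacuum.

Stable big bang formation without symmetry was first proved by Rodnianski and Speck \cite{RS} near the FLRW solutions. Fournodavlos, Rodnianski and Speck \cite{FRS} then treated all sub-critical Kasner solutions on the torus. These proofs use a constant mean curvature (CMC) foliation and are global in space. Beyer and Oliynyk \cite{BO} localized the FLRW result by taking the scalar field as a time function. Their method was extended to all sub-critical Kasner solutions with a non-trivial scalar field by Beyer, Oliynyk and Zheng \cite{BOZ} for $n=4$, and by Zheng \cite{Zheng} for all $n\geq4$.

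The known results that cover the whole sub-critical regime all require the data to be controlled in a Sobolev space whose order depends on the Kasner exponents. In the main theorem of \cite{Zheng}, the frame variables are small in $H^{k_0+k_1}$. Here $k_0>\frac{n-1}2+1$ is the order needed for local existence, and $k_1$ is an unspecified number of additional derivatives that is not bounded over the regime. It is suggested there, on the basis of the linear theory of \cite{Li}, that additional derivatives cannot be avoided near the boundary of the regime. The main purpose of this article is to show that one can take $k_1=0$ throughout.

\subsection{The Einstein-scalar field equations}
We write $d=n-1\geq3$ and consider
\begin{equation}\label{ESF}
\Ric_g=d\varphi\otimes d\varphi+\tfrac{2}{d-1}V(\varphi)g,\qquad \Box_g\varphi=V'(\varphi),
\end{equation}
with $V\in C^\infty(\R)$. The equations of \cite{Zheng} are the case $V=0$, after rescaling $\varphi$ by $\sqrt2$, and the vacuum equations are the case $V=0$, $\varphi=0$. For a fixed $\lambda\geq0$ we measure the potential by
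\[
[V]_k=\sup_{x\in\R}e^{-2\lambda|x|}\sum_{j\leq k}|V^{(j)}(x)|.
\]
\textit{Initial data} $(h,k,\phi,\psi)$ consist of the induced metric, the second fundamental form, the scalar field and its future normal derivative. They are always assumed to satisfy the constraints
\[
R_h-|k|^2+\theta^2=\psi^2+|d\phi|^2+2V(\phi),\qquad \Div_hk-d\theta=\psi\,d\phi,\qquad\theta:=\tr_hk.
\]
If $\theta>0$, Ringstr\"om's \textit{expansion normalized data} \cite{RinID} are
\[
\Kc=\theta^{-1}k^\sharp,\qquad \Hc=h(\theta^{\Kc}\cdot,\theta^{\Kc}\cdot),\qquad \Psi=\theta^{-1}\psi,\qquad \Phi=\phi+\Psi\ln\theta .
\]
We say that a solution \textit{induces smooth data on the singularity} if, along a foliation on which $\theta\to\infty$, these fields converge in every $C^k$ to $(\mathring\Kc,\mathring\Hc,\mathring\Psi,\mathring\Phi)$, where $\mathring\Hc$ is a Riemannian metric, $\mathring\Kc$ is $\mathring\Hc$-self-adjoint, and
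\begin{equation}\label{sing-cnstr}
\tr\mathring\Kc=1,\qquad \tr\mathring\Kc^2+\mathring\Psi^2=1,\qquad \Div_{\mathring\Hc}\mathring\Kc=\mathring\Psi\,d\mathring\Phi .
\end{equation}

\subsection{Kasner spacetimes and their particle horizons}
For $V=0$, the Kasner solutions are
\begin{equation}\label{Kasner}
g=-dt^2+\sum_{I=1}^dt^{2p_I}(dx^I)^2,\quad\varphi=p_0\ln t,\qquad \sum_{I=1}^dp_I=1=p_0^2+\sum_{I=1}^dp_I^2 .
\end{equation}
They are \textit{sub-critical} if $p_I+p_J-p_L<1$ for all $I,J,L$ with $I\neq J$. We assume this and $\lambda|p_0|<1$, and we fix $\sigma>0$ such that
\begin{equation}\label{subcrit}
p_I+p_J-p_L\leq1-4\sigma\quad(I\neq J),\qquad \lambda|p_0|\leq1-4\sigma .
\end{equation}
Taking $L=J$ shows that $\Ab:=\diag(1-p_1,\dots,1-p_d)\geq4\sigma$. We use the time $\tau=-\ln t$, which increases towards the singularity. The causal curves are those with $dx/d\tau=e^{-\Ab\tau}w$ and $|w|\leq1$. Hence the \textit{particle horizon} at time $\tau$ of the point $x=0$ of the singularity is the compact convex set
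\[
\Hor_\tau=\Bigl\{\int_\tau^\infty e^{-\Ab r}w(r)\,dr\ \Big|\ |w|\leq1\Bigr\}.
\]

\subsection{Related works}
Oude Groeniger, Petersen and Ringstr\"om \cite{OPR} proved big bang formation without reference to a background solution. Their data are CMC data on a closed manifold with large mean curvature, and the eigenvalues of $\Kc$ must be uniformly separated. Franco-Grisales and Ringstr\"om \cite{FGR} showed that these solutions induce data on the singularity. Their result applies where the limiting eigenvalues are distinct.

Apart from \cite{Zheng}, the work closest to ours is that of Franco-Grisales \cite{FG}, who localized \cite{OPR,FGR} for $n=4$ in a gauge that does not depend on the matter model. His theorem also requires separated eigenvalues, and a number of derivatives that depends on $\sigma$. He notes that the separation condition is expected to be removable, and he mentions the vacuum equations for $n\geq11$ as a case that scalar field time functions do not reach.

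At the linear level, Li \cite{Li} developed a scattering theory on exact Kasner spacetimes by treating each Fourier mode separately before and after its wavelength exceeds the horizon; see also \cite{RinLin}. Petersen \cite{Petersen} studied the linearized vacuum equations in the causal future of a single observer. He also pointed out that Kasner spacetimes arise by zooming in on non-degenerate quiescent singularities.

\subsection{A rough version of the main theorem}
The precise statements are Theorems~\ref{main-thm} and~\ref{formation}.

\begin{thm}
Let $n\geq4$ and let $s>\frac{n-1}2+1$ be an integer. Consider any sub-critical Kasner solution, vacuum solutions included, and any open set $\Uc$ containing $\Hor_0$. All initial data on $\Uc$ that are sufficiently close to the Kasner data at $t=1$ in $H^{s+1}\times H^s\times H^{s+1}\times H^s$ develop a crushing, asymptotically pointwise Kasner singularity at which the curvature blows up. If the data are smooth, the solution induces smooth data on the singularity.

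The same conclusions hold near any point at which smooth data are sub-critical and have mean curvature that is large compared with their expansion normalized $C^{s+2}$ norms.
\end{thm}

The theorem goes beyond \cite{Zheng} and \cite{FG} in three ways.
\begin{enumerate}[(i)]
\item The regularity depends only on the dimension. For $n=4$, smallness of $(h,k)$ in $H^4\times H^3$ suffices in the whole regime. To our knowledge, this is new even for the global problem on the torus.
\item The localization holds in all dimensions and in vacuum, and it uses only a neighborhood of one particle horizon.
\item The eigenvalues need not be distinct, either for the formation of the singularity or for the existence of data on it. In particular, all small smooth perturbations of FLRW induce data on the singularity.
\end{enumerate}

\begin{rem}
The domain cannot be made essentially smaller. If $\Uc$ omits an interior point of $\Hor_0$, then already in the Kasner spacetime the line $x=0$ leaves the domain of dependence of $\Uc$ before it reaches the singularity.

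The condition on $s$ is the standard one for first order symmetric hyperbolic systems. It asks for one derivative more than local existence in wave coordinates \cite{HKM}, and we do not know whether this derivative can be removed. The size of the allowed perturbations does depend on the Kasner exponents. There is no conflict with the unbounded loss of derivatives found in \cite{Li}. That loss concerns the coordinate components of the asymptotic data, whereas our finite regularity statements concern components in an orthonormal frame.
\end{rem}

\subsection{Overview of the proof}
\step{The frame formalism.}
We use the Fermi--Walker frame of \cite{FRS}, zero shift, and a harmonic time function as in \cite{CBR}. The scalar field used as time in \cite{BO,BOZ,Zheng} is a particular harmonic function. In scale invariant variables, the deviation $u$ from Kasner satisfies $\dt u=\Lc(E)u+u*u$, where $\Lc(E)$ has constant coefficients relative to an exponentially decaying frame $E_I$.

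\step{An energy with arbitrarily slow growth.}
The usual energy estimate allows growth $e^{C\tau}$ with $C$ of order one, while $E$ decays only like $e^{-4\sigma\tau}$. Earlier proofs compensate by interpolating with, or commuting with, a number of derivatives that grows as $\sigma\to0$. We prove instead that the top order energy grows at most like $e^{\eta\tau}$ with $\eta$ as small as we wish. For exact Kasner spacetimes this follows from a frequency dependent symmetrizer, based on the same high and low frequency regimes as in \cite{Li}.

\step{Transfer to the perturbed frame.}
The perturbed frame degenerates at different rates and in different directions at different points, so the usual pseudodifferential calculus does not apply uniformly. We quantize the symmetrizer using the orthogonal projection onto the graph of $v\mapsto(E_1v,\dots,E_dv)$. The errors in the resulting calculus are controlled by the supremum norms of the structure coefficients and divergences of the frame, and so cost no derivatives.

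\step{Stability, asymptotics and formation.}
Since $\eta<\sigma$, the spatial derivative terms decay in $H^{s-1}$ and a bootstrap argument closes. For smooth solutions, we pass to a frame adapted to clusters of eigenvalues and iteratively improve the decay of the off-diagonal terms; compare \cite{FGR} for simple eigenvalues. The formation theorem then follows from the stability theorem by rescaling.

\section{Preliminaries}

\subsection{Conventions}
The indices $I,J,L,M,M'$ run from $1$ to $d$, and repeated indices are summed unless they label eigenvalues. Round brackets denote symmetrization. We write $\B_r\subset\R^d$ for the open ball of radius $r$ about the origin, with $\overline\B_0=\{0\}$. The symbol $\partial$ denotes spatial coordinate derivatives, and $f*g$ is a bilinear expression with constant coefficients.

Throughout, $s>\frac d2+1$ is an integer. Thus $s\geq3$, $H^{s-1}$ is an algebra contained in $L^\infty$, and $H^{s-1/4}\subset C^1$. An \textit{$H^s$ solution} is one of class $C^0_\tau H^s\cap C^1_\tau H^{s-1}$.

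\subsection{Calculus inequalities}
On tori, and on balls whose radii lie in a compact subset of $(0,\infty)$, the following hold for $1\leq|\alpha|\leq k$ and $\sum|\alpha_i|\leq k$; see \cite[Ch.~13]{Taylor}:
\begin{align}
\norm{fg}_{H^k}&\lesssim\norm f_{L^\infty}\norm g_{H^k}+\norm g_{L^\infty}\norm f_{H^k},\label{calc1}\\
\norm{[\partial^\alpha,f]\partial g}_{L^2}&\lesssim\norm f_{C^1}\norm g_{H^k}+\norm g_{C^1}\norm f_{H^k},\label{calc2}\\
\norm{\partial^\alpha(fg)-f\partial^\alpha g-g\partial^\alpha f}_{L^2}&\lesssim\norm f_{C^1}\norm g_{H^{k-1}}+\norm g_{C^1}\norm f_{H^{k-1}},\label{calc3}\\
\norm{\partial^{\alpha_1}f\cdots\partial^{\alpha_j}f}_{L^2}&\lesssim\norm f_{L^\infty}^{j-1}\norm f_{H^k}.\label{calc4}
\end{align}
We also use Friedrichs' lemma \cite{Friedrichs}: if $X$ is a compactly supported $C^1$ vector field and $J_\ep$ is a mollifier, then $[J_\ep,X]$ is bounded on $L^2$ by $C\norm X_{C^1}$ and tends strongly to zero.

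\subsection{Energy estimates on shrinking domains}
\begin{lem}\label{energy-lem}
Let $E_I$ be time dependent $C^1$ vector fields, and let $B^I$ be constant symmetric matrices with $|\zeta_IB^I|\leq|\zeta|$ for all $\zeta\in\R^d$. Let $\beta(\tau,x)$ be Lipschitz, with bounded sublevel sets $D_\tau=\{\beta(\tau,\cdot)<0\}$ on which
\begin{equation}\label{spacelike}
\dt\beta\geq\Bigl(\sum_I(E_I\beta)^2\Bigr)^{1/2}\quad\text{a.e.}
\end{equation}
If $v\in C^0_\tau L^2$ solves $\dt v=B^IE_Iv+\Fc$, then, with norms in $L^2(D_\tau)$,
\[
\norm{v(\tau_2)}^2\leq\norm{v(\tau_1)}^2+\int_{\tau_1}^{\tau_2}\bigl(C\norm{\Div E}_{L^\infty}\norm v^2+2\norm\Fc\norm v\bigr)\,d\tau .
\]
\end{lem}
\begin{proof}
Multiply by $\chi(\beta)v$, where $\chi$ is non-increasing and supported in $(-\infty,0)$, and integrate by parts, using Friedrichs' lemma. The terms containing $\chi'$ are non-positive by \eqref{spacelike}. Now let $\chi$ increase to the indicator function of $(-\infty,0)$.
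\end{proof}

\subsection{Order notation}
For a smooth function on $[\tau_1,\infty)\times B$, where $B$ is a closed ball, we write $f=\Oc(w)$ if $\norm{f(\tau)}_{C^k(B)}\leq C_ke^{-w\tau}$ for every $k$.

\begin{lem}\label{ode-lem}
Let $f_1,\dots,f_m$ be smooth and satisfy $\dt f_i=-\mu_if_i+\sum_jb_{ij}f_j+g_i$, and let $w_i\leq\mu_i-\sigma$ be constants. Suppose that $g_i=\Oc(w_i)$, and that the matrix $(e^{(w_i-w_j)\tau}b_{ij})$ is $\Oc(0)$ and has norm at most $\sigma/2$ for large $\tau$. Then $f_i=\Oc(w_i)$.
\end{lem}
\begin{proof}
The vector $F=(e^{w_i\tau}f_i)$ solves $\dt F=MF+\Oc(0)$, where $M=\Oc(0)$ and $\ip{Mv}v\leq-\frac\sigma2|v|^2$ for large $\tau$. Hence $F$ is bounded. By induction, each spatial derivative of $F$ solves the same equation with a bounded source.
\end{proof}

\section{Frame Formalism in Harmonic Time}

\subsection{Variables}
Let $g=-N^2d\tau^2+h$, with $\tau$ increasing to the past, so that the future unit normal is $e_0=-N^{-1}\dt$ and $\dt h=-2Nk$. Let $e_I$ be a Fermi--Walker transported orthonormal frame for $h$, and write $[e_I,e_J]=\gamma_{IJL}e_L$. We define $\ell=\ln N$, $E_I=Ne_I$, $K_{IJ}=Nk(e_I,e_J)$, $P=Ne_0\varphi$ and
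\begin{equation}\label{defs}
c_{IJL}=N\gamma_{IJL},\qquad U_I=E_I\ell,\qquad Q_I=E_I\varphi .
\end{equation}
We abbreviate $\Theta=\tr K$, $A_{IJ}=\Theta\delta_{IJ}-K_{IJ}$, $a_I=c_{IJJ}$ and
\[
(A\star c)_{IJL}=A_{IM}c_{MJL}+A_{JM}c_{IML}-A_{LM}c_{IJM}.
\]
The gauge condition $\Box_g\tau=0$ reads $\dt\ell=-\Theta$.

\subsection{A complete system and constraints}
The Gauss and Codazzi equations show that the constraints are $\Hf=0$ and $\Mf_J=0$, where
\begin{align*}
\Hf&=2E_Ia_I+\Theta^2-|K|^2-P^2-2U_Ia_I-|a|^2-\tfrac14c_{IJL}(c_{IJL}+2c_{ILJ})-|Q|^2-2e^{2\ell}V(\varphi),\\
\Mf_J&=E_IK_{IJ}-E_J\Theta+A_{JI}(U_I+a_I)-A_{IL}c_{JIL}-PQ_J .
\end{align*}
The frame expressions for the curvature of $h$ used here can be found in \cite[\S1.4]{FGR}. They also show that, in any orthonormal frame for $h$, the tensor
\[
\Rc=N^2\Ric_h-N\nabla^2N-N^2\bigl(d\varphi\otimes d\varphi+\tfrac2{d-1}V(\varphi)h\bigr)
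\]
has the components
\begin{equation}\label{R-def}
\begin{split}
\Rc_{IJ}&=E_Lc_{L(IJ)}+E_{(I}(a-U)_{J)}-U_{(I}a_{J)}-a_Lc_{L(IJ)}-c_{I(LM)}c_{J(LM)}\\
&\quad+\tfrac14c_{LMI}c_{LMJ}-Q_IQ_J-\tfrac2{d-1}e^{2\ell}V(\varphi)\delta_{IJ}.
\end{split}
\end{equation}
The ADM equations and the time derivatives of \eqref{defs} give
\begin{align}
\dt E_I&=-A_{IJ}E_J,\qquad\dt\ell=-\Theta,\qquad\dt\varphi=-P,\label{ev-E}\\
\dt K_{IJ}&=\Rc_{IJ},\label{ev-K}\\
\dt P&=-E_IQ_I+a_IQ_I+e^{2\ell}V'(\varphi),\label{ev-P}\\
\dt c_{IJL}&=E_IK_{JL}-E_JK_{IL}-(A\star c)_{IJL},\label{ev-c}\\
\dt Q_I&=-E_IP-A_{IJ}Q_J,\label{ev-Q}\\
\dt U_I&=-E_I\Theta-A_{IJ}U_J-2\Mf_I.\label{ev-U}
\end{align}
As in \cite{BOZ,Zheng}, a multiple of the momentum constraint has been added in the last equation. We call \eqref{ev-E}--\eqref{ev-U}, with $\Rc$ given by \eqref{R-def} and with $c,U,Q$ regarded as independent unknowns, the \textit{reduced system}. A solution of it, or its data on a slice, is \textit{geometric} if the $E_I$ form a frame, \eqref{defs} holds and $\Hf=\Mf=0$. In that case we also have
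\begin{gather}
[E_I,E_J]=(c_{IJL}+U_I\delta_{JL}-U_J\delta_{IL})E_L,\label{bracket}\\
\sum_{\text{cyclic in }I,J,L}\bigl(E_Ic_{JLM}-U_Ic_{JLM}+c_{JLM'}c_{IM'M}\bigr)=0.\label{Jacobi}
\end{gather}

The Kasner solution is $E=e^{-\Ab\tau}\partial$, $\ell=-\tau$, $\varphi=-p_0\tau$, $K=\bar K:=\diag(p_1,\dots,p_d)$, $P=p_0$ and $c=U=Q=0$. We therefore set
\[
u=(K-\bar K,\,P-p_0,\,c,\,U,\,Q),\qquad\hat\ell=\ell+\tau,\qquad\hat\varphi=\varphi+p_0\tau .
\]

\subsection{Symmetric hyperbolicity}
Put $z=a-U$. By \eqref{ev-c} and \eqref{ev-U}, the principal part of $\dt z_J$ is $E_IK_{IJ}$. For a vector $u=(K,P,c,U,Q)$, with $K$ symmetric and $c_{IJL}=-c_{JIL}$, we use the norm
\[
|u|^2=|K|^2+|P|^2+\tfrac12|c|^2+|z|^2+|Q|^2 .
\]
The principal part of \eqref{ev-K}--\eqref{ev-U} is then $B^IE_Iu$, where the $B^I$ are constant and symmetric, with
\[
\ip{B^Lu}u=2\bigl(c_{LIJ}K_{IJ}+K_{LJ}z_J-PQ_L\bigr).
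\]
Since $c_{11J}=0$, we have $|\ip{B^1u}u|\leq|u|^2$, and by rotation invariance $|\zeta_IB^I|\leq|\zeta|$. Thus the reduced system is symmetric hyperbolic, and Lemma~\ref{energy-lem} applies to it.

\section{A Linear Estimate with Arbitrarily Slow Growth}
Linearize \eqref{ev-K}--\eqref{ev-U} at $u=0$, omit $V$ and $\Mf$, and replace $E_I$ by $i\xi_I$ with $\xi\in\R^d$. In this section $K$ and $P$ denote the linearized variables, and $u$ is complex. The result is the system $\dot u=\Lc(\xi)u$ given by
\begin{equation}\label{lin}
\begin{gathered}
\dot K_{IJ}=i\xi_Lc_{L(IJ)}+i\xi_{(I}(a-U)_{J)},\qquad\dot c_{IJL}=i\xi_IK_{JL}-i\xi_JK_{IL}-(\Ab\star c)_{IJL},\\
\dot U=-i\xi\tr K-\Ab U,\qquad\dot P=-i\xi\cdot Q,\qquad\dot Q=-i\xi P-\Ab Q .
\end{gathered}
\end{equation}
In the same way, \eqref{Jacobi}, $\Mf=0$ and $\frac12\Hf=0$ give the constraints $\Cc(\xi)u=0$:
\begin{align}
i(\xi_Ic_{JLM}+\xi_Jc_{LIM}+\xi_Lc_{IJM})&=0,\label{lin-J}\\
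i(K\xi-\xi\tr K)_J+\Ab_{JI}(U_I+a_I)-\Ab_{IL}c_{JIL}-p_0Q_J&=0,\label{lin-M}\\
i\xi\cdot a+\Ab_{IJ}K_{IJ}-p_0P&=0.\label{lin-H}
\end{align}
For vector fields $X_I$, we write $\Lc(X)$ and $\Cc(X)$ for the operators obtained by replacing $i\xi_I$ with $X_I$.

\subsection{Symbols}
Let $y=(y_0,\dots,y_d)=(1,\xi)$ and $\pi_{ab}=y_ay_b/|y|^2$ for $0\leq a,b\leq d$. Let $\Ac^0$ be the set of polynomials in the $\pi_{ab}$ with matrix coefficients, and let $\Ac^1\supset\Ac^0$ be the set of sums $\sum_aq_ay_a$ with $q_a\in\Ac^0$. Equivalently, $\Ac^j$ consists of the functions $r(\xi)/|y|^{2k}$, where $k\geq0$ and $r$ is a polynomial of degree at most $2k+j$. Elements of $\Ac^0$ extend continuously to $\R P^d$, which we identify with the set of real symmetric matrices $\pi$ satisfying $\pi^2=\pi$ and $\tr\pi=1$.

From now on, a dot denotes the derivative along the flow
\begin{equation}\label{flow}
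\dot\xi=-\Ab\xi,\qquad\dot u=\Lc(\xi)u .
\end{equation}
With $\bar{\mathbb A}=\diag(0,-\Ab)$ we have
\begin{equation}\label{pi-dot}
\dot\pi=(1-\pi)\bar{\mathbb A}\pi+\pi\bar{\mathbb A}(1-\pi),
\end{equation}
so $\dot S\in\Ac^0$ whenever $S\in\Ac^0$.

\subsection{Symmetrization}
\begin{lem}\label{sym-lem}
For every $\eta>0$ there are $c_0>0$ and a Hermitian $S\in\Ac^0$ such that, for all $\xi\in\R^d$ and $u\in\ker\Cc(\xi)$,
\[
\ip{Su}u\geq c_0|u|^2\quad\text{and}\quad\ip{(\dot S+S\Lc+\Lc^*S)u}u\leq\eta\ip{Su}u .
\]
\end{lem}
\begin{proof}
The left side of the second inequality is the derivative of $\ip{Su}u$ along \eqref{flow}. All derivatives below are evaluated at a point where $\Cc(\xi)u=0$.

\step{High frequencies.}
Let $\omega=|\xi|$, $\nu=\xi/\omega$, $\Pi=1-\nu\otimes\nu$, and
\[
\mu=\Ab\nu\cdot\nu>0,\qquad m=\Pi\Ab\nu,\qquad A^\perp=\Pi\Ab\Pi .
\]
Then $\dot\omega=-\mu\omega$, $\dot\nu=-m$ and $\dot\Pi=m\otimes\nu+\nu\otimes m$. For any $u$, define
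\[
f_{JL}=\nu_Ic_{IJL},\quad b=f\nu,\quad f\Pi=F^++F^-,\quad G=\Pi K\Pi,\quad j=\Pi K\nu,
\]
where $F^+$ is symmetric and $F^-$ is antisymmetric. Note that $\Pi f=f$. In the estimates of this step we assume $\omega\geq1$.

By \eqref{lin-J} we have $c_{IJL}=\nu_If_{JL}-\nu_Jf_{IL}$, and so $a=(\tr F^+)\nu-b$. Applying $\Pi$ to \eqref{lin-M} gives
\begin{equation}\label{j-eq}
i\omega j=(A^\perp-\mu)b-F^-m-F^+m-(\tr F^+)m-\Pi\Ab U+p_0\Pi Q .
\end{equation}
In particular $j=O(|u|/\omega)$. From \eqref{lin} we obtain
\[
\Pi\dot f=i\omega\Pi K-\mu f-A^\perp f+f\Ab .
\]
Decomposing this identity, and using \eqref{j-eq} in the first line, we find
\begin{align}
\Pi\dot b&=i\omega j-A^\perp b=-\mu b-F^-m+O(|F^+|+|U|+|Q|),\label{b-eq}\\
\Pi\dot F^-\Pi&=-\mu F^-+b\otimes m-m\otimes b-[A^\perp,F^+],\label{Fm-eq}\\
\Pi\dot F^+\Pi&=i\omega\tilde G-\mu F^+,\notag
\end{align}
where
\[
\tilde G:=G+(i\omega)^{-1}\bigl(b\otimes m+m\otimes b-[A^\perp,F^-]\bigr).
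\]
Moreover $\Pi\dot G\Pi=i\omega F^++m\otimes j+j\otimes m$. By \eqref{b-eq} and \eqref{Fm-eq}, $\dot b$ and $\dot F^-$ are $O(|u|)$, and therefore
\[
\Pi\dot{\tilde G}\Pi=i\omega F^++O(|u|/\omega).
\]
Finally, \eqref{lin-H} and the identity $K\nu\cdot\nu=\tr K-\tr G$ give
\[
\tr\dot K=i\xi\cdot(2a-U)=-i\xi\cdot U-2\mu\tr K+O(|G|+|j|+|P|).
\]

Now set
\[
\mathsf e_1=|F^+|^2+|\tilde G|^2+|P|^2+|Q|^2,\qquad\mathsf e_2=|\tr K|^2+|U|^2,\qquad\mathsf e_3=|b|^2+\tfrac12|F^-|^2 .
\]
The terms of order $\omega$ cancel in $\dot{\mathsf e}_1$ and in $\dot{\mathsf e}_2$, and the terms coupling $b$ to $F^-$ cancel in $\dot{\mathsf e}_3$. Since $\Ab>0$, it follows that
\[
\dot{\mathsf e}_1\leq C\omega^{-1}|u|^2,\qquad\dot{\mathsf e}_2\leq C(\mathsf e_1\mathsf e_2)^{1/2}+C\omega^{-1}|u|^2,\qquad\dot{\mathsf e}_3\leq C\bigl((\mathsf e_1+\mathsf e_2)\mathsf e_3\bigr)^{1/2}.
\]
For $0<\varkappa\leq1$, the form $\mathsf e=\mathsf e_1+\varkappa^2\mathsf e_2+\varkappa^4\mathsf e_3$ thus satisfies $\dot{\mathsf e}\leq C\varkappa\mathsf e+C\omega^{-1}|u|^2$. On $\ker\Cc(\xi)$, the tensor $c$ is determined by $(F^\pm,b)$ and $K$ is determined by $(G,j,\tr K)$, while $j$ and $G-\tilde G$ are $O(|u|/\omega)$. Hence $\mathsf e$ is comparable to $|u|^2$ there for large $\omega$. Fixing $\varkappa$ small, we get $\dot{\mathsf e}\leq\frac\eta2\mathsf e$ for all large $\omega$.

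\step{Low and intermediate frequencies.}
Let $\varrho=\omega^2/(1+\omega^2)=1-\pi_{00}$. The coefficients of $\mathsf e$ are polynomials in $(\omega^{-1},\nu)=y/\omega$, and they are unchanged when $(\omega,\nu)$ is replaced by $(-\omega,-\nu)$. They are therefore polynomials in $y_ay_b/\omega^2=\pi_{ab}/\varrho$. For a large integer $k$, the form $\varrho^k\mathsf e$ then belongs to $\Ac^0$ and vanishes to second order at $\xi=0$. Put
\[
S_0=\varrho^k\mathsf e+(1-\varrho)|u|^2 .
\]
On $\ker\Cc(\xi)$ this form is comparable to $|u|^2$, uniformly in $\xi$.

For large $\omega$, both $1-\varrho$ and $\dot\varrho$ are $O(\omega^{-2})$, so $\dot S_0\leq\eta S_0$. At $\xi=0$ we have $\dot S_0=2\re\ip{\Lc(0)u}u\leq0$. Indeed, $\dot z=-\Ab z$ there, and $\Ab\star$ is diagonal with the positive entries $1-p_I-p_J+p_L$. By continuity, $\dot S_0\leq\eta S_0$ for small $\omega$ as well. On the remaining compact annulus, $\dot S_0\leq CS_0$.

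The function $\dot\varrho=-2\Ab\xi\cdot\xi/(1+\omega^2)^2$ is non-positive everywhere and bounded away from zero on that annulus. Hence $(1+\varrho)^{k'}S_0$ has the required properties if $k'$ is large.
\end{proof}

\subsection{A calculus for almost commuting vector fields}
We call real, compactly supported $C^1$ vector fields $X_1,\dots,X_d$ on $\R^d$ \textit{$\ep$-flat} if
\[
[X_I,X_J]=C_{IJL}X_L\ \text{ with }C_{IJL}\text{ continuous},\qquad|C_{IJL}|\leq\ep,\qquad|\Div X_I|\leq\ep .
\]
They need not be linearly independent. Put $Y_0=1$ and $Y_I=-iX_I$, and let $\mathcal V=\{v\in L^2\mid X_Iv\in L^2\text{ for all }I\}$. By Friedrichs' lemma, $C_c^\infty$ is dense in $\mathcal V$ in the graph norm. Let $\Pbb=(\Pbb_{ab})$ be the orthogonal projection of $(L^2)^{d+1}$ onto the closed subspace
\[
\Gamma=\{(Y_0v,\dots,Y_dv)\mid v\in\mathcal V\}.
\]
By definition, $\norm{\Pbb_{ab}}\leq1$ and
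\begin{equation}\label{P-ids}
\Pbb_{ab}^*=\Pbb_{ba},\qquad\Pbb_{ab}=Y_a\Pbb_{0b},\qquad\sum_b\Pbb_{ab}Y_b=Y_a\ \text{ on }\mathcal V .
\end{equation}
We write $T\approx T'$ if $\norm{(T-T')v}_{L^2}\leq C\ep\norm v_{L^2}$ for all $v\in\mathcal V$, with $C$ independent of $\ep$ and of the $X_I$. For example, $Y_a^*\approx Y_a$.

For $q\in\Ac^1$, we fix an expression of $q$ in terms of $\pi_{ab}$ and $y_a$, and obtain $\Op(q)$ by substituting $\Pbb_{ab}$ and $Y_a$. For $q\in\Ac^0$ we use an expression without $y_a$, so that $\Op(q)$ is bounded independently of the $X_I$.

\begin{lem}\label{calc-lem}
The operators $\Pbb_{ab}$ preserve $\mathcal V$, and the following hold.
\begin{enumerate}[(a)]
\item Up to $\approx$, $\Op(q)$ is independent of the expression and of the order of the factors. Moreover $\Op(q)^*\approx\Op(q^*)$, and $\Op(q)\Op(q')\approx\Op(qq')$ if $q$ or $q'$ lies in $\Ac^0$.
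\item If $q\in\Ac^0$ is Hermitian and non-negative and $\eta>0$, then $\re\ip{\Op(q)v}v\geq-\eta\norm v^2$ whenever $\ep\leq\ep_0(q,\eta)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathsf m(r)$ be a norm-$C^1$ family of bounded operators on $(L^2)^{d+1}$ with $\mathsf m(0)=1$. For small $r$, the orthogonal projection onto $\mathsf m(r)\Gamma$ is $\mathsf m\Pbb(\Pbb\mathsf m^*\mathsf m\Pbb+1-\Pbb)^{-1}\Pbb\mathsf m^*$. Its derivative at $r=0$ is
\begin{equation}\label{dP}
(1-\Pbb)\mathsf m'(0)\Pbb+\Pbb\mathsf m'(0)^*(1-\Pbb).
\end{equation}

Let $\Phi_r$ be the flow of $X_L$, let $\mathsf J_r$ be its Jacobian, and set $T_rv=v\circ\Phi_r$. Then $\Phi_r^*X_I=m_{IJ}(r)X_J$, where $\partial_rm_{IJ}=(C_{LIM}\circ\Phi_r)m_{MJ}$ and $m(0)=1$. The unitary operator $\mathsf J_r^{1/2}T_r$ therefore maps $\Gamma$ onto $\mathsf m(r)\Gamma$, where $\mathsf m(r)=\mathsf J_r^{1/2}\diag(1,m(r))$. It conjugates $\Pbb$ to the projection onto this subspace. Since $\mathsf m'(0)$ and $\partial_r\mathsf J_r|_{r=0}$ are $O(\ep)$, formula \eqref{dP} gives
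\[
\limsup_{r\to0}|r|^{-1}\norm{[T_r,\Pbb_{ab}]}\leq C\ep .
\]
For $v\in\mathcal V$, we have $r^{-1}(T_r-1)v\to X_Lv$ in $L^2$, while $r^{-1}(T_r-1)\Pbb_{ab}v\to X_L\Pbb_{ab}v$ as distributions. Hence $\Pbb_{ab}v\in\mathcal V$, and
\begin{equation}\label{comm}
Y_c\Pbb_{ab}\approx\Pbb_{ab}Y_c .
\end{equation}

By \eqref{P-ids}, $Y_c\Pbb_{ab}-Y_a\Pbb_{cb}=[Y_c,Y_a]\Pbb_{0b}$ on $\mathcal V$. This vanishes if $a=0$ or $c=0$, and otherwise it equals $-iC_{caL}\Pbb_{Lb}\approx0$. Using \eqref{comm} and taking adjoints, we obtain
\begin{equation}\label{swap}
\Pbb_{ab}Y_c\approx\Pbb_{cb}Y_a,\qquad\Pbb_{ab}Y_c\approx\Pbb_{ac}Y_b .
\end{equation}

Consider a product of $k$ factors $\Pbb_{ab}$ and one factor $Y_c$, which may be $Y_0=1$. Up to $\approx$, \eqref{comm} allows us to move $Y_c$ to any position, and \eqref{swap} allows us to exchange its index with any other index. These exchanges generate all permutations. So, up to $\approx$, the product is symmetric in its $2k+1$ indices.

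Given two expressions for $q$, use the last identity in \eqref{P-ids}, which also holds for $\pi_{ab}$ and $y_a$, to give all monomials the same $k$. The symmetrized coefficients are then those of the homogeneous polynomial of degree $2k+1$ in $y$ that equals $|y|^{2k}q$ for $y_0=1$. They depend only on $q$. This proves the first claim in (a), and the other claims follow from it.

If (b) failed, there would be $\ep_j$-flat families violating it, with $\ep_j\to0$. Consider the $C^*$-algebra of bounded sequences of operators on $L^2$, modulo the sequences that tend to zero in norm. By (a), the classes of the $\Pbb_{ab}$ are self-adjoint, commute, and satisfy the polynomial relations that define $\R P^d$. Their joint spectrum thus lies in $\R P^d$. By Gelfand's theorem, the class of $\Op(q)$ is non-negative, and so it has the form $T^*T$. This means that $\Op(q)=T_j^*T_j+o(1)$ in norm along the sequence, a contradiction.
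\end{proof}

\begin{lem}\label{Garding}
Let $q\in\Ac^1$ be Hermitian, with $\ip{q(\xi)u}u\leq0$ for all $\xi$ and all $u\in\ker\Cc(\xi)$. For every $\eta>0$ there are $\Lambda,\ep_0>0$ such that, for all $\ep_0$-flat families and all $v$ with components in $\mathcal V$,
\[
\re\ip{\Op(q)v}v\leq\eta\norm v^2+\Lambda\norm{\Cc(X)v}^2 .
\]
\end{lem}
\begin{proof}
Write $\Cc(\xi)=\Cc_1(\xi)+\Cc_0$, with $\Cc_1$ linear in $\xi$, and let $|\nu|=1$. We first note that the range of $\Cc_0$ lies in that of $\Cc_1(\nu)$. Indeed, \eqref{lin-J} has no lower order term. The choice $K=\nu\otimes\Pi w+\Pi w\otimes\nu-\frac{\nu\cdot w}{d-1}\Pi$ gives $K\nu-\nu\tr K=w$ for any $w$. The choice $c_{IJL}=\nu_I\Pi_{JL}-\nu_J\Pi_{IL}$ satisfies \eqref{lin-J} and has $\nu\cdot a\neq0$. Thus $\Cc_0=\Cc_1(\nu)J_\nu$ for some matrix $J_\nu$. If $u\in\ker\Cc_1(\nu)$, it follows that
\begin{equation}\label{approx}
u_\omega:=(1+J_\nu/\omega)^{-1}u\in\ker\Cc(\omega\nu),\qquad u_\omega\to u\quad\text{as }\omega\to\pm\infty .
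\end{equation}

Next, $\Cc_1$ is $O(d)$-equivariant, so the eigenvalues of $\Cc_1(\nu)^*\Cc_1(\nu)$ do not depend on $\nu$. The orthogonal projection $\varpi(\nu)$ onto $\ker\Cc_1(\nu)$ therefore satisfies $1-\varpi=\mathsf r(\Cc_1^*\Cc_1)\Cc_1^*\Cc_1$ for a fixed polynomial $\mathsf r$.

We have $q(\omega\nu)=\omega q_1(\nu)+O(1)$, where $q_1$ is an odd polynomial. Using \eqref{approx} with both signs of $\omega$ shows that $\varpi q_1\varpi=0$. Hence
\[
q_1=Z_1\Cc_1+(Z_1\Cc_1)^*,\qquad Z_1:=\tfrac12(1+\varpi)q_1\mathsf r(\Cc_1^*\Cc_1)\Cc_1^* .
\]
As $Z_1$ is an even polynomial in $\nu$, we can replace products $\nu_I\nu_J$ by $\pi_{IJ}$ to obtain $Z\in\Ac^0$. The symbol $q_0=q-Z\Cc-\Cc^*Z^*$ has vanishing leading part, so it lies in $\Ac^0$.

Let $D=\Cc^*\Cc/|y|^2\in\Ac^0$. At every point of $\R P^d$ we have $q_0\leq0$ on $\ker D$. This holds by assumption at finite $\xi$, and by \eqref{approx} at infinity, where $D=\Cc_1^*\Cc_1$. By compactness, $q_0\leq\frac\eta4+\Lambda_0D$ for some $\Lambda_0$. Lemma~\ref{calc-lem} gives $\Op(D)\approx\Op(\Cc^*/|y|^2)\Cc(X)$, where the first factor is bounded. For small $\ep$ it then gives
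\[
\re\ip{\Op(q)v}v\leq\bigl(\tfrac\eta2+C\ep\bigr)\norm v^2+C\norm v\norm{\Cc(X)v},
\]
and the lemma follows.
\end{proof}

\subsection{The linear estimate}
\begin{prop}\label{lin-prop}
For every $\eta>0$ there are $\ep,C_\eta>0$ with the following property. Let $X_I\in C^0([\tau_1,\tau_2],C^1)$ be supported in a fixed compact set and $\ep$-flat at each time. Assume that $\dt X_I=-A_{IJ}X_J$, where $A\in C^0([\tau_1,\tau_2],L^\infty)$ and $|A-\Ab|\leq\ep$. If $v,\Fc,\Gc\in C^0([\tau_1,\tau_2],L^2)$ satisfy
\[
\dt v=\Lc(X)v+\Fc,\qquad\Cc(X)v=\Gc,
\]
then
\[
\norm{v(\tau_2)}\leq C_\eta e^{\eta(\tau_2-\tau_1)}\Bigl(\norm{v(\tau_1)}+\sup_{[\tau_1,\tau_2]}\bigl(\norm\Fc+\norm\Gc\bigr)\Bigr).
\]
\end{prop}
\begin{proof}
By Friedrichs' lemma, the spatial mollifications of $v$ solve the same equations with sources that converge to $\Fc$ and $\Gc$ in $C^0_\tau L^2$. We may thus assume that $v\in C^1_\tau H^1$.

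Let $S$ and $c_0$ be as in Lemma~\ref{sym-lem}, and put $\Ec=\re\ip{\Op(S)v}v$. Lemma~\ref{Garding}, applied to $c_0-S$, gives
\begin{equation}\label{coercive}
\tfrac{c_0}2\norm v^2\leq\Ec+\Lambda\norm\Gc^2 .
\end{equation}
We have $\Gamma(\tau+r)=\mathsf m(r)\Gamma(\tau)$ with $\mathsf m'(0)=\diag(0,-A(\tau))$. Comparing \eqref{dP} with \eqref{pi-dot} shows that $\dt\Pbb_{ab}\approx\Op(\dot\pi_{ab})$, and hence that $\dt\Op(S)\approx\Op(\dot S)$. By Lemma~\ref{calc-lem}(a),
\[
\dt\Ec\leq\re\ip{\Op(\dot S+S\Lc+\Lc^*S)v}v+C\ep\norm v^2+C\norm\Fc\norm v .
\]
We now apply Lemma~\ref{Garding} to $\dot S+S\Lc+\Lc^*S-\eta S$, with $\eta c_0/8$ in place of $\eta$. For small $\ep$, this and \eqref{coercive} yield
\[
\dt\Ec\leq\eta\Ec+\tfrac{\eta c_0}2\norm v^2+C(\norm\Fc^2+\norm\Gc^2)\leq2\eta\Ec+C(\norm\Fc^2+\norm\Gc^2).
\]
Gr\"onwall's inequality and \eqref{coercive} complete the proof.
\end{proof}

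\section{Nonlinear Estimates}
Fix $R,\kappa>0$, and set
\[
\eta=\sigma/4,\qquad r(\tau)=R+\kappa e^{-\sigma\tau},\qquad\Dc_T=\{(\tau,x)\mid0\leq\tau<T,\ |x|<r(\tau)\}.
\]
In this section, norms at time $\tau$ are taken over $\B_{r(\tau)}$. We consider data and potentials with
\begin{equation}\label{small}
\norm{(E,u,\ell,\varphi)(0)}_{H^s}+[V]_{s+1}\leq\delta .
\end{equation}

\begin{prop}\label{apriori}
There are $\delta_0,C>0$, independent of $T$, with the following property. Let $\delta\leq\delta_0$, and suppose that a geometric $H^s$ solution on $\Dc_T$ satisfies \eqref{small} and
\begin{equation}\label{boot}
\norm u_{H^{s-1}}+e^{-\eta\tau}\norm u_{H^s}+e^{\sigma\tau}\norm E_{H^s}\leq\delta^{1/2}\qquad(0\leq\tau<T).
\end{equation}
Then, for $0\leq\tau<T$,
\begin{gather}
\norm u_{H^{s-1}}+\norm u_{C^1}+e^{-\eta\tau}\norm u_{H^s}+e^{2\sigma\tau}\norm E_{H^s}\leq C\delta,\label{improved}\\
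\norm{(c,\,U,\,Q,\,E_Iu,\,\dt u,\,e^{2\ell}V(\varphi))}_{H^{s-1}}\leq C\delta e^{-\sigma\tau}.\label{decay}
\end{gather}
\end{prop}
\begin{proof}
We estimate the frame and the potential first, then the lower order terms, and finally the terms of highest order.

\step{The frame and the potential.}
Write $\dt E=-\Ab E+u*E$. Duhamel's formula and Gr\"onwall's inequality give $\norm E_{H^{s-1}}\lesssim\delta e^{-3\sigma\tau}$. Then \eqref{calc1} gives
\[
\norm{u*E}_{H^s}\lesssim\delta^{1/2}\norm E_{H^s}+\delta e^{(\eta-3\sigma)\tau},
\]
and the same argument yields $\norm E_{H^s}\lesssim\delta e^{-2\sigma\tau}$.

By \eqref{ev-E} and \eqref{boot}, we have $\norm{(\hat\ell,\hat\varphi)}_{L^\infty}\lesssim\delta^{1/2}(1+\tau)$ and $\norm{(\hat\ell,\hat\varphi)}_{H^s}\lesssim e^{\eta\tau}$. So $e^{2\ell+2\lambda|\varphi|}\lesssim e^{-7\sigma\tau}$ by \eqref{subcrit}. For every $k$ for which the right side is finite, \eqref{calc4} now gives
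\begin{equation}\label{pot}
\norm{e^{2\ell}(V,V')(\varphi)}_{H^k}\leq C_k[V]_{k+1}e^{-6\sigma\tau}\bigl(1+\norm{(\hat\ell,\hat\varphi)}_{H^k}\bigr).
\end{equation}
For $k=s$, the right side is $\lesssim\delta e^{-\sigma\tau}$.

\step{Lower order terms.}
We have $\norm{E_Iu}_{H^{s-1}}\lesssim\norm E_{H^{s-1}}\norm u_{H^s}\lesssim\delta e^{-\sigma\tau}$. Equations \eqref{ev-c}--\eqref{ev-U}, with $\Mf=0$, are ordinary differential equations for $(c,U,Q)$ with sources of the form $E_Iu$. Their damping matrix is within $C\delta^{1/2}$ in $H^{s-1}$ of a constant diagonal matrix with entries at least $4\sigma$. Hence $\norm{(c,U,Q)}_{H^{s-1}}\lesssim\delta e^{-\sigma\tau}$. Inserting this into the equations proves \eqref{decay}, and integrating in time gives $\norm u_{H^{s-1}}\lesssim\delta$.

\step{Highest order terms.}
Let $|\alpha|\leq s$. Since the solution is geometric,
\[
\dt\partial^\alpha u=\Lc(E)\partial^\alpha u+\Fc_\alpha,\qquad\Cc(E)\partial^\alpha u=\Gc_\alpha .
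\]
The sources consist of terms $[\partial^\alpha,E_I]u$, terms $\partial^\alpha(u*u)$ and potential terms. By \eqref{calc1}, \eqref{calc2} and \eqref{pot},
\[
\norm{\Fc_\alpha}_{L^2}+\norm{\Gc_\alpha}_{L^2}\lesssim\delta e^{\eta\tau}.
\]

We first record a rough estimate. Adding twice the momentum constraint as in \eqref{ev-U} makes the equation for $\partial^\alpha u$ symmetric. Lemma~\ref{energy-lem} therefore gives
\begin{equation}\label{crude}
\norm{\partial^\alpha u(\tau_2)}_{L^2(\B_{\tilde r(\tau_2)})}\leq e^{C(\tau_2-\tau_1)}\bigl(\norm{\partial^\alpha u(\tau_1)}_{L^2(\B_{\tilde r(\tau_1)})}+C\delta e^{\eta\tau_2}\bigr)
\end{equation}
for every radius function $\tilde r\leq r$ such that $|x|-\tilde r$ satisfies \eqref{spacelike}. Let $T_1$ be a constant, to be chosen below. Taking $\tilde r=r$, we get $\norm{u(\tau)}_{H^s}\leq C(T_1)\delta$ for $\tau\leq T_1+1$.

Now fix $\tau>T_1+1$. Choose time independent cutoff functions $\chi,\tilde\chi$ with values in $[0,1]$ and supports in $\B_{r(\tau-1)}$, such that $\chi=1$ on $\B_{r(\tau-1/2)}$, $\tilde\chi=1$ on the support of $\chi$, and $|\partial\chi|+|\partial\tilde\chi|\lesssim e^{\sigma\tau}$. On the interval $[\tau-T_1-1,\tau-1]$, the decay of $E$ gives
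\[
|E_I\chi|+|E_I\tilde\chi|\leq C(T_1)\delta .
\]
By \eqref{bracket}, the fields $X_I=\tilde\chi E_I$ are then $C(T_1)\delta$-flat. They satisfy $\dt X_I=-A_{IJ}X_J$, where we set $A=\Ab$ outside $\B_{r(\tau-1)}$.

If $\delta$ is small, depending on $T_1$, then Proposition~\ref{lin-prop} with rate $\eta/2$ applies to $v=\chi\partial^\alpha u$ on this interval, with sources bounded by $C(T_1)\delta e^{\eta\tau}$. It controls $\partial^\alpha u(\tau-1)$ on $\B_{r(\tau-1/2)}$. On the last interval $[\tau-1,\tau]$ we use \eqref{crude} with $\tilde r(\tau')=r(\frac{\tau+\tau'}2)$. Summing over $\alpha$, we arrive at
\[
\norm{u(\tau)}_{H^s}\leq C_1e^{\eta T_1/2}\norm{u(\tau-T_1-1)}_{H^s}+C(T_1)\delta e^{\eta\tau},
\]
where $C_1$ does not depend on $T_1$. We choose $T_1$ so that $C_1e^{-\eta T_1/2}\leq\frac12$, and only then choose $\delta_0$. Iteration gives $\norm u_{H^s}\lesssim\delta e^{\eta\tau}$.

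Finally, interpolation between this bound and \eqref{decay} shows that the increment of $u$ over a subinterval of $[\tau,\tau+1]$ has $H^{s-1/4}$ norm $\lesssim\delta e^{(3\eta-\sigma)\tau/4}$. These bounds are summable, so $\norm u_{C^1}\lesssim\delta$.
\end{proof}

\section{Local Existence and Propagation of the Constraints}
We use the standard local theory of quasilinear symmetric hyperbolic systems; see \cite{Kato} and \cite[Ch.~16]{Taylor}. On a torus, $H^s$ data for the reduced system generate a unique $H^s$ solution. Its time of existence is bounded below in terms of the $H^s$ norm of the data, and it is smooth if the data are smooth.

\begin{prop}\label{cnstr-prop}
Consider an $H^s$ solution of the reduced system on $\{\beta<0,\ \tau_1\leq\tau\leq\tau_2\}$, where $\beta$ is as in Lemma~\ref{energy-lem}. If it is geometric at $\tau=\tau_1$, then it is geometric throughout, and it defines a solution of \eqref{ESF}.
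\end{prop}
\begin{proof}
Since $\dt\beta\geq0$, each point is joined to the initial slice by a line of constant $x$. By \eqref{ev-E}, the $E_I$ remain a frame. They define, with $N=e^\ell$, a metric $g$ for which $e_I=N^{-1}E_I$ is Fermi--Walker transported and $K=Nk$. The fields $N\gamma$ and $E_I\varphi$ solve the linear ordinary differential equations \eqref{ev-c} and \eqref{ev-Q}, so they equal $c$ and $Q$. Equation \eqref{ev-P} then says that $\Box_g\varphi=V'(\varphi)$.

Let $Z_I=E_I\ell-U_I$. By \eqref{ev-E} and \eqref{ev-U},
\begin{equation}\label{Z-eq}
\dt Z_I=2\Mf_I-A_{IJ}Z_J .
\end{equation}
We write $\simeq$ for equality up to linear combinations of $Z$, $E_IZ$, $\Mf$ and $\Hf$ with bounded coefficients. Let $\Sc=\Ric_g-d\varphi\otimes d\varphi-\frac2{d-1}V(\varphi)g$. The geometric interpretations of $\Rc$, $\Mf$ and $\Hf$ are valid with $U+Z$ in place of $U$. Hence
\[
N^2\Sc_{IJ}=-E_{(I}Z_{J)}-Z_{(I}a_{J)},\quad N^2\Sc_{0J}=\Mf_J+A_{JI}Z_I,\quad N^2(\Sc_{00}+\Sc_{II})=\Hf-2Z_Ia_I .
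\]
By the Bianchi identity and the equation for $\varphi$, the tensor $\Sc-\frac12(\tr_g\Sc)g$ is divergence free. This gives
\[
\dt\Hf\simeq-2E_I\Mf_I,\qquad2\dt\Mf_J\simeq E_IE_IZ_J-E_J(\Hf+E_IZ_I).
\]
Because $s\geq3$ and $H^{s-1}$ is an algebra, all terms here lie in $C^0_\tau L^2$, and the identities used are justified by approximating the metric and the scalar field by smooth ones.

Put $w=\Hf+E_IZ_I$ and $T_{IJ}=E_IZ_J-w\delta_{IJ}$. With \eqref{Z-eq} we obtain
\[
\dt(2\Mf_J)\simeq E_IT_{IJ},\qquad\dt T_{IJ}\simeq E_I(2\Mf_J),\qquad\dt w\simeq0,\qquad\dt Z\simeq0 .
\]
This is a homogeneous linear system of the type in Lemma~\ref{energy-lem}, with vanishing initial data. Hence $Z$, $\Mf$, $\Hf$ and $\Sc$ vanish.
\end{proof}

\begin{prop}\label{global}
If $\delta\leq\delta_0$, with $\delta_0$ sufficiently small, then geometric data on $\B_{R+\kappa}$ that satisfy \eqref{small} generate a geometric $H^s$ solution on $\Dc_\infty$ for which \eqref{improved} and \eqref{decay} hold. It is smooth if the data are smooth on $\overline\B_{R+\kappa}$.
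\end{prop}
\begin{proof}
As long as \eqref{boot} holds, $\beta=|x|-r(\tau)$ satisfies \eqref{spacelike}. Solutions on $\Dc_T$ are then unique by Lemma~\ref{energy-lem} and geometric by Proposition~\ref{cnstr-prop}. Extending the data to a large torus gives a solution satisfying \eqref{boot} for a short time.

Suppose that the maximal such time $T$ is finite. By Proposition~\ref{apriori}, the $H^s$ norm stays bounded, and \eqref{boot} holds with $\frac12\delta^{1/2}$ on the right. We extend the solution to the torus at a time close to $T$ and apply local existence again. This continues the solution and \eqref{boot} beyond $T$, a contradiction. Smoothness is preserved if we use a total extension operator.
\end{proof}

\section{Localized Big Bang Stability}

\subsection{Past stability of the Kasner solutions}
For $\Omega\subset[0,\infty)\times\R^d$, let $\Omega_\tau$ denote its slice at time $\tau$.

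\begin{thm}\label{main-thm}
Let $d=n-1\geq3$, let $s>\frac d2+1$ be an integer, and let $p_0,\dots,p_d$, $\lambda$ and $\sigma$ satisfy \eqref{Kasner} and \eqref{subcrit}. Let $\rho\geq0$ and $\ep>0$, and let $\Uc\subset\R^d$ be an open set containing $\overline\B_\rho+\Hor_0$. Then there are $\delta>0$, $\tau_*>0$, $\rho'>\rho$ and a relatively open set $\Omega\subset[0,\infty)\times\R^d$, with $\Omega_0\subset\Uc$ and $[0,\infty)\times\overline\B_{\rho'}\subset\Omega$, such that the following holds.

If a potential $V$ and initial data on $\Uc$ satisfy
\[
\norm{h-\mathrm{id}}_{H^{s+1}(\Uc)}+\norm{k-\bar K}_{H^s(\Uc)}+\norm\phi_{H^{s+1}(\Uc)}+\norm{\psi-p_0}_{H^s(\Uc)}+[V]_{s+1}\leq\delta,
\]
then there is a geometric $H^s$ solution of the reduced system on $\Omega$. It defines a solution $(g,\varphi)$ of \eqref{ESF} that induces the given data on $\Omega_0$, and every future inextendible causal curve in $\Omega$ reaches $\Omega_0$. Moreover:
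\begin{enumerate}[(a)]
\item The solution is asymptotically pointwise Kasner. The frame components $\Kc_{IJ}$ and the function $\Psi$ converge in $H^{s-1}(\B_{\rho'})$ at the rate $e^{-\sigma\tau}$, and the spatial derivative terms in \eqref{ev-K}--\eqref{ev-U} decay at the same rate. The limiting eigenvalues $\mathring p_I(x)$ and the limit $\mathring p_0(x)$ of $\Psi$ are sub-critical Kasner exponents within $\ep$ of $p_I$ and $p_0$.

\item The singularity is crushing, with $\theta\gtrsim e^{\tau/2}$ on $\Omega$. Uniformly on $\overline\B_{\rho'}$, as $\tau\to\infty$,
\begin{gather*}
\theta^{-4}R_{abcd}R^{abcd}\to4\sum_I\mathring p_I^2(1-\mathring p_I)^2+4\sum_{I<J}\mathring p_I^2\mathring p_J^2>0,\\
\theta^{-2}R_g\to-\mathring p_0^2,\qquad\theta^{-4}R_{ab}R^{ab}\to\mathring p_0^4 .
\end{gather*}

\item Consider a past inextendible causal curve that starts in $[\tau_*,\infty)\times\overline\B_\rho$, or at a point $(0,x)$ with $|x|\leq\rho-\frac1{4\sigma}$. It stays in $[0,\infty)\times\overline\B_{\rho'}$, and $\tau\to\infty$ along it. If it is a geodesic, then it is past incomplete and cannot be continued in any $C^2$ extension.

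\item If the data are smooth and $[V]_k<\infty$ for all $k$, then the solution is smooth and induces smooth data on the singularity over $\overline\B_{\rho'}$. The fields $(\Kc,\Hc,\Psi,\Phi)$ converge at the rate $e^{-\sigma\tau/4}$ in every $C^k$. No further smallness is required, and the $\mathring p_I$ need not be distinct.
\end{enumerate}
\end{thm}

Perturbations of Kasner data on a torus are covered by lifting them to $\R^d$ and taking $\rho$ large.

\subsection{Proof of Theorem~\ref{main-thm}}
Choose $\kappa>0$ with $\overline\B_{\rho+5\kappa}+\Hor_0\subset\Uc$, and set $\rho'=\rho+\kappa$ and $R=\rho+2\kappa$. Let $\delta_1\leq\delta_0$ be a small constant that depends only on the parameters in the theorem. Choose $\tau_*$ so that the Kasner frame $e^{-\Ab\tau_*}\partial$ has norm at most $\delta_1/2$ in $H^s(\B_{R+\kappa})$. The constant $\delta$ is chosen last.

\step{Global-in-time existence.}
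At $\tau=0$, take $\ell=0$ and $e_I=(h^{-1/2})_{IJ}\partial_J$. Cut off the difference between the resulting variables and their Kasner values outside a neighborhood of $\overline\B_{\rho+4\kappa}+\Hor_0$, and regard the result as data on a large torus. Apply Lemma~\ref{energy-lem}, \eqref{calc1}, \eqref{calc2} and \eqref{calc4} to the difference from the Kasner solution, with the potential terms as sources. For small $\delta$, this shows that the solution of the reduced system exists on $[0,\tau_*]$ and stays within $C(\tau_*)\delta$ of the Kasner solution in $H^s$.

For $\tau<\tau'$ and $|w|\leq1$ we have $\Hor_{\tau'}-\int_\tau^{\tau'}e^{-\Ab r}w\,dr\subset\Hor_\tau$. So $\dist(x,\Hor_\tau)$ is non-decreasing in $\tau$ along the causal curves of the Kasner metric. For small $\delta$, the function
\[
\beta=\dist(x,\Hor_\tau)-\rho-3\kappa-\kappa e^{-\tau}
\]
is therefore increasing along all curves with $dx/d\tau=w_IE_I$, $|w|\leq1$ and $\tau\leq\tau_*$. In particular it satisfies \eqref{spacelike}, and by Proposition~\ref{cnstr-prop} the solution is geometric on $\{\beta<0\}$. At time $\tau_*$, this set contains $\overline\B_{R+\kappa}$.

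The reduced system is unchanged if we replace $(\tau,\ell,\varphi)$ by $(\tau-\tau_*,\ell+\tau_*,\varphi+p_0\tau_*)$ and $V$ by $e^{-2\tau_*}V(\cdot-p_0\tau_*)$. By \eqref{subcrit}, this does not increase $[V]_k$. Proposition~\ref{global}, with $\delta_1$ in place of $\delta$, thus continues the solution to
\[
\Omega=\{0\leq\tau<\tau_*,\ \beta<0\}\cup\{\tau\geq\tau_*,\ |x|<r(\tau-\tau_*)\}.
\]
The defining functions of both pieces decrease along future directed causal curves, so such curves remain in $\Omega$ until they reach $\Omega_0$.

\step{Kasner behavior and curvature blow up.}
By \eqref{decay}, $K$ and $P$ converge in $H^{s-1}(\B_R)$, at the rate $e^{-\sigma\tau}$, to limits $K_\infty$ and $P_\infty$ within $C\delta_1$ of $\bar K$ and $p_0$. The constraint $\Hf=0$ gives $|K_\infty|^2+P_\infty^2=\Theta_\infty^2$, where $\Theta_\infty=\tr K_\infty$. Since $\Kc=K/\Theta$ and $\Psi=P/\Theta$, part (a) follows.

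The bound on $\theta=e^{-\ell}\Theta$ follows from $\dt\ell=-\Theta$. The Gauss and Codazzi equations, \eqref{ESF} and \eqref{decay} show that, up to errors $O(e^{-\sigma\tau})$,
\[
N^2R_{IJLM}=K_{IL}K_{JM}-K_{IM}K_{JL},\quad N^2R_{0IJL}=0,\quad N^2R_{0I0J}=(\Theta K-K^2)_{IJ}.
\]
Thus $\theta^{-2}R_{abcd}$ converges at each $x$ to the curvature tensor at $t=1$ of the Kasner solution with exponents $\mathring p(x)$, in a rotated frame. This gives the limits in (b). The first limit is positive because $\sum\mathring p_I=1$ and each $\mathring p_I<1$.

\step{Geodesic incompleteness.}
A causal curve satisfies $dx/d\tau=w_IE_I$ with $|w|\leq1$. Its coordinate displacement is at most $\frac1{4\sigma}+\frac\kappa2$ during $[0,\tau_*]$, and at most $C\delta_1\leq\frac\kappa2$ afterwards. This proves the first claim in (c).

For a geodesic with affine parameter $\varsigma$, let $\mathfrak e=N\,d\tau/d\varsigma$. The geodesic equation gives $\frac d{d\tau}\ln\mathfrak e=K(w,w)-U\cdot w$, and so
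\[
\frac d{d\tau}\ln\frac{d\varsigma}{d\tau}=-\Theta-K(w,w)+U\cdot w .
\]
The relations in \eqref{Kasner} imply $p_I>-1$, so the right side is bounded above by a negative constant if $\delta_1$ is small. Hence $\varsigma$ has finite range. The blow up in (b) excludes a continuation in a $C^2$ extension.

\step{Higher derivatives.}
We now assume the hypotheses of (d) and shift the time as above, so that $\tau_*=0$. Let
\[
\mathsf y_k^2=\sum_{|\alpha|\leq k}\norm{\partial^\alpha(u,e^{\sigma\tau}E,\hat\ell,\hat\varphi)}^2_{L^2(\B_{r(\tau)})}.
\]
By \eqref{improved}, $u$ and $e^{\sigma\tau}E$ are bounded in $C^1$. Apply $\partial^\alpha$ to the reduced system. The algebraic terms in which all derivatives fall on one factor have coefficients that are bounded independently of $\alpha$. The other algebraic terms are bounded by $C_k\mathsf y_{k-1}$, by \eqref{calc3}. The commutators with $E_I$ and the potential terms are bounded by $C_ke^{-\sigma\tau}(1+\mathsf y_k)$, by \eqref{calc2} and \eqref{pot}. Lemma~\ref{energy-lem} gives the integrated form of
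\[
\dt\mathsf y_k^2\leq2(C_*+C_ke^{-\sigma\tau})\mathsf y_k^2+C_k(1+\mathsf y_{k-1})\mathsf y_k,
\]
with $C_*$ independent of $k$. By induction, $\mathsf y_k\leq C_ke^{(C_*+1)\tau}$ for all $k$.

Every quantity in \eqref{decay} therefore grows at most like $e^{2(C_*+1)\tau}$ in every $H^k$. As in \cite{FRS}, we interpolate between this bound, with $k$ arbitrarily large, and the decay in $L^2$. On $\overline\B_R$ this yields
\begin{equation}\label{smooth-decay}
E,\ c,\ U,\ Q,\ \dt K,\ \dt P,\ e^{2\ell}V(\varphi)=\Oc(\sigma/2),\qquad\ln\theta=\tau\Theta_\infty+\Oc(0).
\end{equation}

\step{A frame adapted to clusters of eigenvalues.}
Fix $x_0\in\overline\B_{\rho'}$, and let $q_I$ be the eigenvalues of $K_\infty(x_0)$. Define
\[
\mu_I=\Theta_\infty(x_0)-q_I,\qquad\mu_{IJL}=\mu_I+\mu_J-\mu_L,\qquad D_{IJ}=|q_I-q_J| .
\]
For small $\delta_1$ we have $\mu_I\geq3\sigma$, and $\mu_{IJL}\geq3\sigma$ for $I\neq J$. We say that $I$ and $J$ belong to the same \textit{block} if $D_{IJ}=0$.

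Riesz projections and the Gram--Schmidt process give a smooth map $K\mapsto O(K)$ into the orthogonal matrices, defined near $K_\infty(x_0)$, such that $K'=OKO^{\mathrm T}$ is block diagonal and equals $\diag(q_I)$ at $K_\infty(x_0)$. We work on a small closed ball about $x_0$ and for large $\tau$, so that $K'$ is as close to $\diag(q_I)$ as we wish.

Let $e'=Oe$, and define $E',c',U',Q'$ from this frame as in Section~3. With $\Sigma=(\dt O)O^{\mathrm T}=\Oc(\sigma/2)$ and $\mathsf M=K'+\Sigma$, we have
\begin{gather}
\dt E'=(\mathsf M-\Theta)E',\quad\dt U'=(\mathsf M-\Theta)U'-E'\Theta,\quad\dt Q'=(\mathsf M-\Theta)Q'-E'P,\label{rot1}\\
\begin{split}
\dt c'_{IJL}&=E'_I\mathsf M_{JL}-E'_J\mathsf M_{IL}-\Theta c'_{IJL}\\
&\quad+\mathsf M_{IM}c'_{MJL}+\mathsf M_{JM}c'_{IML}-c'_{IJM}\mathsf M_{ML},
\end{split}\label{rot2}\\
\dt K'=[\Sigma,K']+\Rc',\label{rot3}
\end{gather}
where $\Rc'$ is given by \eqref{R-def} in the primed variables. We claim that, for every $\Lambda\in\{0,\sigma,2\sigma,\dots\}$,
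\begin{equation}\label{claim}
\Rc'_{IJ},\ \Sigma_{IJ}=\Oc\bigl(\tfrac\sigma2+\min\{D_{IJ},\Lambda\}\bigr).
\end{equation}
It suffices to prove this for $\Rc'$. Indeed, on an off-diagonal block, \eqref{rot3} reads $[\Sigma,K']=-\Rc'$. Because the spectra of different blocks of $K'$ are separated, this determines that block of $\Sigma$ from the same block of $\Rc'$ through a linear map that is $\Oc(0)$. The case $\Lambda=0$ follows from \eqref{smooth-decay}.

Assume \eqref{claim} for some $\Lambda$. For $x\geq3\sigma$ put $w(x)=\min\{x-\sigma,2\sigma+\Lambda\}$, so that
\begin{equation}\label{w-Lip}
|w(x)-w(x')|\leq\min\{|x-x'|,\Lambda\}.
\end{equation}
Apply Lemma~\ref{ode-lem} to the equations \eqref{rot1} in turn, with damping rates $\mu_I$ and weights $w(\mu_I)$. The matrix $K'-\Theta+\diag(\mu_I)$ is small and couples only components of equal weight. By \eqref{claim} and \eqref{w-Lip}, the weighted matrix coming from $\Sigma$ is $\Oc(\sigma/2)$. Hence
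\[
E'_I,\ U'_I,\ Q'_I=\Oc(w(\mu_I)).
\]
Since $K'$ is block diagonal, $\mathsf M_{JL}=\Oc(\min\{D_{JL},\Lambda\})$. As $|\mu_{IJL}-\mu_I|=D_{JL}$, it follows from \eqref{w-Lip} that $E'_I\mathsf M_{JL}=\Oc(w(\mu_{IJL}))$ for $I\neq J$. Lemma~\ref{ode-lem} now applies in the same way to \eqref{rot2}, and gives
\[
c'_{IJL}=\Oc(w(\mu_{IJL})),\qquad a'_I=\Oc(w(\mu_I)).
\]

Give $E'_I,U'_I,Q'_I,a'_I$ the label $\mu_I$, and give $c'_{IJL}$ the label $\mu_{IJL}$. Apart from the potential term, which is diagonal, each non-zero term of $\Rc'_{IJ}$ is a product of two labeled factors, one of which may be differentiated. Inspection of \eqref{R-def} shows that their labels $x,x'\geq3\sigma$ satisfy $|x-x'|=D_{IJ}$, with one exception. In the terms $c'_{ILM}c'_{JML}$ we have $x+x'=\mu_I+\mu_J$ instead. In both cases $x+x'\geq6\sigma+D_{IJ}$, and therefore
\[
w(x)+w(x')\geq4\sigma+\min\{D_{IJ},\Lambda\}\geq\tfrac\sigma2+\min\{D_{IJ},\Lambda+\sigma\}.
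\]
This proves \eqref{claim} for $\Lambda+\sigma$. After finitely many steps we obtain
\begin{equation}\label{Sigma-final}
\Sigma_{IJ}=\Oc\bigl(\tfrac\sigma2+D_{IJ}\bigr).
\end{equation}

\step{Data on the singularity.}
Let $\Xi=(\ln\theta)K'/\Theta$. The frame $\hat e=e^{-\Xi}e'$ is $\Hc$-orthonormal, and $\Kc$ has the matrix $K'/\Theta$ in it. Since $\dt e'=\mathsf Me'$ and $K'$ commutes with $\Xi$,
\begin{equation}\label{ehat}
\dt\hat e=\Bigl(e^{-\Xi}\Sigma e^{\Xi}-\int_0^1e^{-r\Xi}(\dt\Xi-K')e^{r\Xi}\,dr\Bigr)\hat e .
\end{equation}
By \eqref{smooth-decay}, $\dt\Xi-K'$ is block diagonal and $\Oc(\sigma/3)$. The matrix $\Xi/\tau$ is close to $\diag(q_I)$, and the spatial derivatives of $\Xi$ are $O(\tau)$. If the ball is small enough, the block of $e^{r\Xi}$ containing the index $I$ is therefore $\Oc(-rq_I-\frac\sigma{24})$, uniformly for $|r|\leq1$.

With \eqref{Sigma-final}, the matrix in \eqref{ehat} is thus $\Oc(\sigma/4)$. So $\hat e$ converges at this rate in every $C^k$, and by Liouville's formula the limit is a frame. Hence the tensor fields $\Hc$ and $\Kc$ converge, $\mathring\Hc$ is a Riemannian metric, and $\mathring\Kc$ is self-adjoint. The function $\Psi=P/\Theta$ converges by \eqref{smooth-decay}, and so does $\Phi$, because
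\[
\dt\Phi=\Psi\,\dt\ln\Theta+(\ln\theta)\,\dt\Psi=\Oc(\sigma/3).
\]
Finitely many of these balls cover $\overline\B_{\rho'}$.

It remains to verify \eqref{sing-cnstr}. By the Hamiltonian constraint, $\mathsf h:=\tr\Kc^2+\Psi^2-1=\Oc(\sigma/2)$. We have
\[
(\Div_h\Kc)_j=(\det h)^{-1/2}\partial_i\bigl((\det h)^{1/2}\Kc^i_j\bigr)-\tfrac12\tr(\Kc h^{-1}\partial_jh),
\]
and the same formula holds for $\Hc=h\theta^{2\Kc}$, whose determinant is $\theta^2\det h$. Hence
\[
\Div_\Hc\Kc=\Div_h\Kc+d\ln\theta\circ\Kc-\tr\bigl(\Kc\,d(\Kc\ln\theta)\bigr).
\]
By the momentum constraint, the first two terms on the right add up to $d\ln\theta+\Psi\,d\varphi$. Substituting $\varphi=\Phi-\Psi\ln\theta$ gives
\[
\Div_\Hc\Kc-\Psi\,d\Phi=-\mathsf h\,d\ln\theta-\tfrac12(\ln\theta)\,d\mathsf h\longrightarrow0 .
\]
This completes the proof of Theorem~\ref{main-thm}. \qed

\subsection{Big bang formation without a background solution}
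\begin{thm}\label{formation}
Let $d\geq3$, $s=\lfloor d/2\rfloor+2$ and $\sigma,\zeta>0$, and suppose that $[V]_k<\infty$ for all $k$. There is a $\theta_*>1$ with the following property. Consider smooth initial data with $\theta>0$ on the ball of radius $\theta_0^{-3\sigma}$ about $0\in\R^d$, where $\theta_0=\theta(0)\geq\theta_*$. Assume that, on this ball,
\[
\norm{\Hc^{-1}}_{C^0}+\norm{(\Hc,\Kc,\Phi,\Psi)}_{C^{s+2}}\leq\zeta,\qquad\norm{d\ln\theta}_{C^{s+1}}\leq\zeta\ln\theta_0 .
\]
Assume also that the eigenvalues $p_I$ of $\Kc(0)$ and the number $p_0=\Psi(0)$ satisfy \eqref{subcrit}.

Then, after a constant rescaling, a constant shift of the scalar field and a change of coordinates fixing $0$, the data near $0$ satisfy the hypotheses of Theorem~\ref{main-thm} for some sub-critical Kasner solution, with $\rho=\frac1{4\sigma}$ and $\ep=\sigma$. In particular, the Kretschmann scalar blows up along every past inextendible causal curve from $0$, every such geodesic is incomplete, and the solution induces smooth data on the singularity.
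\end{thm}
\begin{proof}
It suffices to show that every sequence of such data with $\theta_0\to\infty$ has a subsequence for which the conclusion eventually holds. We may assume that $\Hc(0)$, $\Kc(0)$ and $\Psi(0)$ converge. We now let $p_I$ and $p_0$ denote the limiting values, which satisfy \eqref{subcrit}, and we group equal $p_I$ into blocks. The rescaled data and potential are
\[
\tilde h=\theta_0^2h,\quad\tilde k=\theta_0k,\quad\tilde\phi=\phi-\phi(0),\quad\tilde\psi=\theta_0^{-1}\psi,\quad\tilde V=\theta_0^{-2}V(\cdot+\phi(0)).
\]
Since $|\phi(0)|\leq\zeta+|\Psi(0)|\ln\theta_0$, we have $[\tilde V]_{s+1}\lesssim\theta_0^{-8\sigma}\to0$.

\step{An almost commuting frame.}
On the shrinking balls, $\theta/\theta_0\to1$ and $\Kc-\Kc(0)\to0$ uniformly. Riesz projections and the Gram--Schmidt process give an $\Hc$-orthonormal frame $\hat e_I$, bounded in $C^{s+2}$, in which the matrix of $\Kc$ is block diagonal and tends to $\bar K$.

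The frame $X_I=\theta_0^{-1}\theta^\Kc\hat e_I=\mathsf M_{IJ}\hat e_J$ is $\tilde h$-orthonormal, and $\mathsf M$ is block diagonal. The block containing $I$ and its inverse are bounded in $C^{s+2}$ by $\theta_0^{p_I-1+o(1)}$ and $\theta_0^{1-p_I+o(1)}$, respectively. Write $[X_I,X_J]=\tilde\gamma_{IJL}X_L$. Expanding the bracket gives, for $I\neq J$,
\[
\norm{X_I}_{C^{s+2}}+\norm{\tilde\gamma_{IJL}}_{C^{s+1}}\leq\theta_0^{o(1)}\bigl(\theta_0^{p_I-1}+\theta_0^{p_J-1}+\theta_0^{p_I+p_J-p_L-1}\bigr)\leq\theta_0^{-4\sigma+o(1)}.
\]
It follows that $\tilde\gamma$, $\tilde k(X_I,X_J)-\bar K_{IJ}$, $\tilde\phi$ and $\tilde\psi-p_0$ tend to zero uniformly, together with their derivatives along the $X_I$ of order at most $s+1$.

\step{Coordinates.}
Let $R_1=\frac1{2\sigma}+1$, so that $\overline\B_\rho+\Hor_0\subset\B_{R_1}$. For $|y|\leq10R_1$, let $\Upsilon(y)$ be the image of $0$ under the time one flow of $y^IX_I$. This is defined for large $\theta_0$, because $|X_I|=o(\theta_0^{-3\sigma})$. Let $\vartheta^L_i\,dy^i$ be the pull-back of the dual coframe. The structure equations give
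\[
\vartheta^L_i(y)=\delta^L_i-\int_0^1r\,\tilde\gamma_{IJL}(\Upsilon(ry))\,y^I\vartheta^J_i(ry)\,dr .
\]
Since $\partial_i(f\circ\Upsilon)=\vartheta^I_i\,(X_If)\circ\Upsilon$, induction on the number of derivatives shows that $\vartheta\to\mathrm{id}$ in $C^{s+1}$. Thus $\Upsilon$ is a local diffeomorphism, and the pulled back data converge in $C^{s+1}$ to $(\mathrm{id},\bar K,0,p_0)$. Passing to the limit in the Hamiltonian constraint shows that $p_0,\dots,p_d$ satisfy the relations in \eqref{Kasner}.

It remains to show that $\Upsilon$ is injective on $\B_{R_1}$. The pulled back fields $X_I$ converge to $\partial_I$ in $C^1$. By the contraction mapping principle, any two points $y,y'\in\B_{R_1}$ are therefore joined by the time one flow of $w^IX_I$ for some $w\in\R^d$. If $\Upsilon(y)=\Upsilon(y')$, then $w^IX_I$ has an orbit $x(r)$ of period one in the original ball. As in \cite{Yorke}, its velocity has mean zero and $|x''|\leq o(1)|x'|$, which forces $x'=0$. Hence $w=0$ and $y=y'$. Theorem~\ref{main-thm} now applies with $\Uc=\B_{R_1}$ for all large $\theta_0$.
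\end{proof}

\begin{rem}
Theorem~\ref{formation} can be applied at every point of a closed manifold, using a fixed finite atlas. It then gives curvature blow up along all past inextendible causal curves, as in \cite{OPR}. The data need not be CMC, their eigenvalues need not be distinct, and the regularity depends only on the dimension.
\end{rem}

\end{document}
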